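\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\cB}{\mathcal B}
\newcommand{\dB}{\dot{\mathcal B}}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\p}{\partial}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\re}{Re}
\def\be{\begin{equation}}
\def\ee{\end{equation}}

\begin{document}
\title{The sharp Sobolev threshold in the Cauchy problem for incompressible neo-Hookean materials}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the Sobolev regularity needed to solve the equations of incompressible neo-Hookean elasticity in $\R^d$, $d\ge2$. For velocity and displacement gradient of any size, the Cauchy problem is locally well-posed in $H^s$ for every $s>d/2$, and in the endpoint Besov space $B^{d/2}_{2,1}$. Uniqueness is unconditional, and nothing extra is assumed of the vorticities. The range is optimal: the Eulerian equations exhibit norm inflation in $H^s$ for every $0<s\le d/2$. For large data, Andersson and Kapitanski had reached $s>7/4$ ($d=2$) and $s>2$ ($d=3$), and H.~Zhang had reached $s>(d+1)/2$ ($d=2,3$). The proof of well-posedness combines the bilinear wave estimates of Candy and Herr with the inversion of a variable coefficient div--curl system. At $s=d/2$ we superpose concentrated pulses to build a small solution which changes the wavelength of a passing shear wave by an arbitrarily large factor.
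\end{abstract}

\tableofcontents

\section{Introduction}

The motion of an elastic body filling $\R^d$, $d\ge2$, is described by the position $x(t,\xi)$ of the particle labelled $\xi$. Let $F=\nabla_\xi x$ be the deformation gradient. For an incompressible neo-Hookean body the action is
\[
\iint \tfrac12|\p_tx|^2-\tfrac12|F|^2+p\,(\det F-1)\;d\xi\,dt ,
\]
and with $\Box=\p_t^2-\Delta_\xi$ the equations of motion \emph{in the Lagrange picture} are
\be\label{Lag}
\Box x+F^{-T}\nabla_\xi p=0,\qquad \det F=1 .
\ee
We let $F$ tend at infinity to a fixed matrix $A\in SL(d,\R)$, and write
\[
\p x=(\p_tx,F),\qquad U=(\p_tx,F-A).
\]

\emph{In the Euler picture} the same quantities are regarded as functions of $(t,x)$:
\[
V(t)=U(t)\circ x(t,\cdot)^{-1}=(v,u_1,\dots,u_d).
\]
Thus $v$ is the velocity and $v_a=A_a+u_a$ are the columns of $F$. With summation over repeated indices, they obey
\be\label{Eul}
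\p_tv+v\cdot\nabla v-v_a\cdot\nabla v_a+\nabla p=0,\qquad
\p_tv_a+v\cdot\nabla v_a-v_a\cdot\nabla v=0,
\ee
\be\label{con}
\dv v=0,\qquad \det(v^i_a)=1,\qquad v_a\cdot\nabla v_b=v_b\cdot\nabla v_a .
\ee
The constraints \eqref{con} say that $V$ comes from a volume preserving motion, and they imply $\dv v_a=0$. Data satisfying them are called \emph{admissible}. In the Lagrange picture this means $\det F=1$ and $\p_t\det F=0$ at the initial time. A \emph{solution} is a distributional solution of \eqref{Lag}, or of \eqref{Eul}--\eqref{con}, with $\nabla p$ continuous in time with values in $L^2$.

We ask for which $s$ the problem is well-posed for $V(0)\in H^s$. For $s>d/2+1$ the energy method applies. Andersson and Kapitanski \cite{AK} went below this value by means of Strichartz estimates for the vorticities. Under an additional H\"older type condition on $\curl u_a(0)$, they proved existence and uniqueness for $s>7/4$ if $d=2$ and $s>2$ if $d=3$. They obtained continuous dependence for $s\ge(7+\sqrt{65})/8$ and $s>1+\sqrt{3/2}$, respectively. H.~Zhang \cite{Z} exploited a null form of wave map type in \eqref{Lag}. For $d=2,3$ this gave well-posedness when $s>(d+1)/2$, and for \emph{small} data when $s>d/2$. Z.~Zhang and Y.~Zhou \cite{ZZ} proved global well-posedness for \emph{small} data in $\dot B^{d/2}_{2,1}$, $d\ge2$. They used the spaces in which Candy and Herr \cite{CH} gave a new solution of the division problem for wave maps, first solved by Tataru \cite{Ta}. For small smooth data see \cite{Lei} and the references there.

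The equations are invariant under $V(t,x)\mapsto V(\lambda t,\lambda x)$, which singles out $s=d/2$. This scaling does not reduce large data to small data, because it leaves $\|F-A\|_\infty$ unchanged. Nor can one localize by finite speed of propagation, because the pressure is nonlocal.

We proceed as follows. In Section~\ref{sec:lag} the pressure is eliminated, and \eqref{Lag} becomes an elliptic system for $\Box x$ whose source is a null form. In Section~\ref{sec:above} we invert this system, with the low frequencies of $F(0)$ as coefficients, in the spaces of \cite{CH}. Only the high frequency tail of the data has to be small, and the required smallness depends on $\|\p x(0)\|_\infty$ alone. The divergence structure of the determinant gives a Lipschitz bound one derivative below the data, and this yields uniqueness. In Section~\ref{sec:pulse} we show that a concentrated pulse can be added to any smooth solution, with an amplitude limited only by the sup norm of that solution. In Section~\ref{sec:at} we add many such pulses. The plan of first creating a large deformation from data with many scales, and then perturbing at high frequency, is the one Bourgain and Li \cite{BL} used for the ideal fluid at $s=d/2+1$. Section~\ref{sec:below} treats $s<d/2$ by means of explicit solutions.

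\begin{theorem}\label{main}
Let $d\ge2$ and $A\in SL(d,\R)$. Let $X=H^s(\R^d)$ with $s>d/2$, or $X=B^{d/2}_{2,1}(\R^d)$. For every admissible $V(0)\in X$, the system \eqref{Eul}--\eqref{con} has a maximal solution $V\in C([0,T_*)\to X)$, $T_*>0$, and the following hold.
\begin{enumerate}
\item For $T<T_*$, it is the only solution in $C([0,T]\to B^{d/2}_{2,1})$ with these data.
\item $T_*$ is the same for all the spaces $X$ that contain $V(0)$. If $X=H^s$, then $T_*$ is bounded below in terms of $d$, $s$, $A$ and $\|V(0)\|_{H^s}$.
\item If admissible data $V_n(0)$ converge to $V(0)$ in $X$ and $T<T_*$, then $V_n$ exists on $[0,T]$ for large $n$, and $V_n\to V$ in $C([0,T]\to X)$.
\end{enumerate}
The same is true for \eqref{Lag}, with $U$ in place of $V$.
\end{theorem}

\begin{theorem}\label{ill}
Let $d\ge2$. Assume either that $s=d/2$ and $A\in SL(d,\R)$, or that $0<s<d/2$ and $A=\mathrm{Id}$. For every $\epsilon>0$ there are admissible data $V(0)\in C_c^\infty$ and a time $0<T<\min(\epsilon,T_*)$ such that
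\[
\|V(0)\|_{H^s}<\epsilon,\qquad \|V(T)\|_{H^s}>1/\epsilon .
\]
\end{theorem}

Thus, for $A=\mathrm{Id}$ and $s>0$, the Eulerian system is locally well-posed in $H^s$ if and only if $s>d/2$. Theorem~\ref{ill}, like the main theorem of \cite{AK}, is about Eulerian norms. At $s=d/2$ these are not uniformly comparable with Lagrangean norms, and we make no claim about the latter.

Apart from standard harmonic analysis \cite{BCD}, two results are used without proof. One is Theorem~\ref{thm:CH} below. The other is the \emph{classical theory} \cite[Section 2]{AK}: for $s>d/2+1$ the Eulerian system is locally well-posed in $H^s$, the constraints and $\|V(t)\|_{L^2}$ are preserved, and the solution continues as long as the right side of
\[
\|V(t)\|_{H^s}\le\|V(0)\|_{H^s}\exp\Big(c\int_0^t\|\nabla V\|_\infty\,d\tau\Big)
\]
is finite.

\section{Lagrangean picture}\label{sec:lag}

\subsection{Notation}

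We write $\|\cdot\|$ for the $L^2$ norm, $k$ for the Fourier variable, and $D=\sqrt{-\Delta}$. The Leray projection is $\cP$, and $\cP^\perp=1-\cP$. The Littlewood--Paley projections are $P_j$, $j\ge0$, where the symbol of $P_0$ is $1$ for $|k|\le1$ and $0$ for $|k|\ge2$. Their homogeneous versions are $\dot P_j$, $j\in\mathbb Z$, and a dot on a space means that these are used. Put
\[
\cB_\sigma=B^{d/2-1+\sigma}_{2,1},\qquad \sigma=0,1 .
\]
Then $\cB_1=L^2\cap\dB_1\subset H^{d/2}\cap C_0$, $\cB_0\subset L^2$, and $\cB_1\cdot\cB_\sigma\subset\cB_\sigma$. The letter $X$ always denotes a space from Theorem~\ref{main}. A function is \emph{regular} on a compact time interval $I$ if it lies in $C^\infty(I\to H^m)$ for all $m$. A solution is \emph{smooth} if $U$ is regular. The null form is
\[
Q(f,g)=\p_tf\,\p_tg-\nabla f\cdot\nabla g=\tfrac12\big(\Box(fg)-f\Box g-g\Box f\big).
\]

\subsection{Passing between the two pictures}

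The next lemma is proved in Appendix~\ref{app:comp}.

\begin{lemma}\label{comp}
Let $s\ge d/2$, and let $\phi:\R^d\to\R^d$ be a $C^1$ map with $\det\nabla\phi=1$ and $\nabla\phi-A\in H^s\cap L^\infty$. Then $\phi$ is a diffeomorphism, and $f\mapsto f\circ\phi$ is an isomorphism of $H^\theta$ for $0\le\theta<s+1$. The bounds for it and its inverse depend only on $d,s,\theta,A$ and $\|\nabla\phi-A\|_{H^s\cap L^\infty}$.

If $\phi_n$ are such maps, $\phi_n(0)\to\phi(0)$, and $\nabla\phi_n-A\to\nabla\phi-A$ and $f_n\to f$ in $X$, then $f_n\circ\phi_n^{\pm1}\to f\circ\phi^{\pm1}$ in $X$.
\end{lemma}

A solution of \eqref{Lag} with $U\in C_tX$ has $U\in C^1_tL^2\cap C_tH^1$. By the chain rule and Lemma~\ref{comp} it gives a solution $V\in C_tX$ of \eqref{Eul}--\eqref{con}.

Conversely, let $V\in C_tX$ solve \eqref{Eul}--\eqref{con}. The vector fields $\p_t+v\cdot\nabla$ and $v_a\cdot\nabla$ commute, and their coefficients are bounded, continuous and in $H^1_{loc}$. Hence the dual one-forms, which are $dt$ and the components of $F^{-1}(dx-v\,dt)$, are closed. So there is a $C^1$ map $\xi(t,x)$ with
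\[
\nabla_x\xi=F^{-1}\in A^{-1}+C_tX,\qquad \p_t\xi=-F^{-1}v,\qquad \xi(0,0)=0 .
\]
By Lemma~\ref{comp}, its inverse $x(t,\xi)$ solves \eqref{Lag} with $U\in C_tX$. Both passages are continuous in $C_tX$. We may therefore prove each assertion of Theorem~\ref{main} in either picture.

\subsection{Elimination of the pressure}

In this subsection $\det F=1$ is not assumed. Let $C=\cof F=(\det F)F^{-T}$, and define an operator on vector fields by
\[
E_FW=\cP^\perp(C^TW)+\cP(F^TW).
\]
If $|F|\le\Lambda$ and $\det F\ge1/4$, then $E_F$ is invertible on $L^2$, with a bound depending only on $d$ and $\Lambda$. Indeed, in terms of $Z=F^TW$ the equation $E_FW=g$ reads
\[
\cP Z=\cP g,\qquad \cP^\perp\big((\det F)(F^TF)^{-1}Z\big)=\cP^\perp g,
\]
and the Lax--Milgram lemma determines $\cP^\perp Z$.

For $U\in C_t\cB_1$ define the distribution
\be\label{E0}
\cE(x)=\p_t(E_F\p_tx)-\cP^\perp\p_a(C^T\p_ax)-\cP\p_a(F^T\p_ax).
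\ee
The vector $Q(F^T,x)$, with components $Q(\p_ax^i,x^i)$, is a gradient. So if also $U\in C^1_tL^2$, then
\be\label{E1}
\cE(x)=E_F\Box x+\cP^\perp Q(C^T,x).
\ee
The Piola identity $\p_aC^i_a=0$ shows that the variation of $\det F$ in the direction $z$ is $C^i_a\p_az^i=\dv(C^Tz)$. Therefore
\be\label{E2}
\dv\cE(x)=\Box\det F,\qquad (\curl\cE(x))_{ab}=F^i_b\,\Box F^i_a-F^i_a\,\Box F^i_b ,
\ee
where we use the second formula only for regular $U$. If $U$ and $z$ are regular, then
\be\label{E3}
\cE(x+z)-\cE(x)=\cP^\perp\Box(\tilde C^Tz)+\cP\big((F+\nabla z)^T\Box z-(\Box F)^Tz\big),
\ee
where $\tilde C=\int_0^1\cof(F+\theta\nabla z)\,d\theta$. To see this, use $\det(F+\nabla z)-\det F=\dv(\tilde C^Tz)$ for the gradient part, and $(\nabla z)^T\Box x=\nabla(z\cdot\Box x)-(\Box F)^Tz$ for the divergence free part.

\begin{lemma}\label{equiv}
Let $U\in C_t\cB_1$ and $\det F\ge1/4$. If $\cE(x)=0$, then $U\in C^1_tL^2$ and
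\be\label{ode}
\p_t^2x=\Delta x-E_F^{-1}\cP^\perp Q(C^T,x).
\ee
The map $x$ solves \eqref{Lag} if and only if $\cE(x)=0$ and the data are admissible.
\end{lemma}

\begin{proof}
Write $\dot x=\p_tx$. If $\cE(x)=0$, then $E_F\dot x\in C^1_tL^2$ by \eqref{E0}. We have
\[
E_{F(t')}\big(\dot x(t')-\dot x(t)\big)=(E_F\dot x)(t')-(E_F\dot x)(t)-(E_{F(t')}-E_{F(t)})\dot x(t).
\]
Here $\p_tF,\p_tC\in C_tL^2$, $\dot x\in C_tL^\infty$, and $E_{F(t)}^{-1}$ is norm continuous. Dividing by $t'-t$ gives $\dot x\in C^1_tL^2$, and \eqref{ode} follows from \eqref{E1}.

Next, $\cP\cE(x)=0$ says that $F^T\Box x$ is a gradient, and $\cP^\perp\cE(x)=0$ says that $\Box\det F=0$. For admissible data the latter is equivalent to $\det F=1$.
\end{proof}

\section{Above the scaling regularity: $s>\frac d2$, and the Besov endpoint}\label{sec:above}

\subsection{Technical inequalities}

A $U^2$ atom is a step function $\sum_i1_{[t_i,t_{i+1})}f_i$ on $\R$ with $\sum\|f_i\|^2=1$; the last endpoint may be $+\infty$. The space $U^2$ consists of the $\ell^1$ combinations of atoms, with the atomic norm. This norm controls the sup norm and the $2$-variation. For $h$ defined on $I=[t_0,t_1]$ and extended by zero, put
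\[
\|h\|_Y=\sum_\pm\Big\|\int_{-\infty}^te^{\pm i\tau D}h(\tau)\,d\tau\Big\|_{U^2}.
\]
We have $\|h\|_Y\lesssim\|h\|_{L^1L^2}$. Bounded Fourier multipliers act on $Y$, and restriction to a subinterval at most doubles the norm. Define
\begin{gather*}
\|h\|_{N_\sigma}=\sum_{j\ge0}2^{j(d/2-1+\sigma)}\|P_jh\|_Y,\qquad
\|w\|_{S_\sigma}=\|\p w(t_0)\|_{\cB_\sigma}+\|\Box w\|_{N_\sigma},\\
\|y\|_{\cM}=\|y(t_0)\|+\|y\|_{S_0}.
\end{gather*}
The space $N_\sigma$ is the completion of the regular functions. The space $S_\sigma$ is the completion of the functions $w$, modulo constants, with $\p w$ regular. Since $U^2$ is complete, both are spaces of distributions. The definitions and Duhamel's formula give
\be\label{lin}
\|h\|_{N_\sigma}\lesssim\|h\|_{L^1\cB_\sigma},\qquad
\sup_I\|\p w\|_{\cB_\sigma}\lesssim\|w\|_{S_\sigma},
\ee
and the same holds for the dotted norms. Also $\|\nabla w\|_\cM\lesssim\|w\|_{S_1}$, and $\sup_I\|y\|_{\cB_1}\lesssim\|y\|_\cM$ if $|I|\le1$. For regular functions all these norms are continuous in $t_1$.

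\begin{theorem}[Candy--Herr]\label{thm:CH}
For $d\ge2$ and regular $y,y',h$, with constants independent of $I$,
\[
\|yh\|_{\dot N_0}\lesssim\|y\|_{\dot S_0}\|h\|_{\dot N_0},\qquad
\|yy'\|_{\dot S_0}+\|Q(y,y')\|_{\dot N_0}\lesssim\|y\|_{\dot S_0}\|y'\|_{\dot S_0}.
\]
\end{theorem}

This is the summed form of \cite[Theorem 2.2]{CH}; see Remark 2.3 and Section 2.3 there, and \cite[Corollary 3.2]{ZZ}. Those papers bound $yy'$ and $\Box^{-1}(y\Box y')$ on the whole time axis in the norm
\[
\sum_{j,\pm}2^{jd/2}\big\|e^{\pm itD}\dot P_j(y\pm iD^{-1}\p_ty)\big\|_{U^2}.
\]
To get the form above, take $t_0=0$, continue $y$ and $y'$ outside $I$ as free waves, cut them off in the past by \cite[Lemma 2.1]{CH}, and write $h=\Box\,\Box^{-1}h$. The bound for $Q$ follows from the other two.

We need two further estimates, both proved in Appendix~\ref{app:prod}. For an operator $\cL$ acting in $\xi$, set
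\[
\langle \cL\rangle=\sum_{m=\pm d}\big(\|\cL\|_{H^m\to H^m}+\|[D,\cL]\|_{H^m\to H^m}\big).
\]
For multiplication by a function $\beta$ we have $\langle\beta\rangle\lesssim\|\beta\|_{W^{n,\infty}}$ with $n=n(d)$. This is because $[(1-\Delta)^{1/2},\beta]$ is a pseudodifferential operator of order zero and $D-(1-\Delta)^{1/2}$ is a bounded multiplier.

\begin{lemma}\label{oper}
If $|I|\le1$ and $\cL(t)$ is a $C^1$ family of operators, then
\[
\|\cL h\|_{N_\sigma}\lesssim\Big(\sup_I\langle\cL\rangle+\int_I\langle\p_t\cL\rangle\,dt\Big)\|h\|_{N_\sigma},\qquad\sigma=0,1 .
\]
Multiplication by $\beta\in C_b^\infty(I\times\R^d)$ is bounded on $N_\sigma$ and on $\cM$.
\end{lemma}

\begin{lemma}\label{prod}
If $|I|\le1$, then for regular $y,y',h$,
\[
\|yh\|_{N_0}\lesssim\|y\|_\cM\|h\|_{N_0},\qquad
\|yy'\|_\cM+\|Q(y,y')\|_{N_0}\lesssim\|y\|_\cM\|y'\|_\cM .
\]
\end{lemma}

\subsection{A priori estimates near a large background}

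Call $\bar x=\bar x_0(\xi)+t\bar x_1(\xi)$ a \emph{$(\Lambda,R)$-background} if $\bar U=(\bar x_1,\nabla\bar x_0-A)$ has spectrum in $|k|\le2$ and
\[
|\p\bar x(0)|\le\Lambda,\qquad \det\nabla\bar x_0\ge\tfrac12,\qquad\|\bar U\|\le R .
\]
In this subsection \emph{implicit constants depend only on $d$ and $\Lambda$}. By Bernstein's inequality, each derivative of $\p\bar x$ is $O(1)$ for $0\le t\le1$.

Put $\bar E=E_{\nabla\bar x_0}$. We know that $\bar E^{-1}$ is bounded on $L^2$. Repeated use of $[\p_a,\bar E^{-1}]=-\bar E^{-1}[\p_a,\bar E]\bar E^{-1}$ shows that $\bar E^{-1}$ and its adjoint are bounded on $H^m$, $m=1,2,\dots$. So $\bar E^{-1}$ is bounded on all Sobolev spaces and on $\cB_\sigma$. The same identity with $D$ in place of $\p_a$ gives $\langle\bar E^{-1}\rangle\lesssim1$. By Lemma~\ref{oper},
\be\label{inv}
\|\bar E^{\pm1}h\|_{N_\sigma}\lesssim\|h\|_{N_\sigma}\qquad(|I|\le1).
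\ee

\begin{proposition}\label{key}
Let $I\subset[0,T]$, $T\le1$. Then $w\mapsto\cE(\bar x+w)$ is a continuous polynomial map from $S_1$ to $N_1$, and $\|\cE(\bar x)\|_{N_1}\lesssim TR$. If $\|w\|_{S_1}\le\rho\le1$, then for $z\in S_1$,
\be\label{keyest}
\|\cE'(\bar x+w)z-\bar E\Box z\|_{N_\sigma}\lesssim(\rho+T)\|z\|_{S_\sigma},\qquad\sigma=0,1 .
\ee
\end{proposition}

\begin{proof}
By \eqref{E1}, $\cE(\bar x)$ has spectrum in a fixed ball and $L^2$ norm $O(R)$. This gives the bound for $\cE(\bar x)$. It suffices to prove \eqref{keyest} when $\p w$ and $\p z$ are regular. Indeed, the polynomial is then bounded on the unit ball of a dense subspace, so it extends by polarization, and the extension agrees with \eqref{E0} by \eqref{lin}.

Let $x=\bar x+w$, and let $b$ be a fixed polynomial in the entries of a matrix. By Lemmas~\ref{oper} and \ref{prod}, $\|b(F)-b(\nabla\bar x)\|_\cM\lesssim\rho$. The function $b(\nabla\bar x)-b(\nabla\bar x_0)$ is $O(T)$ in each $W^{n,\infty}$, and its time derivatives are $O(1)$. Moreover, $Q(b(\nabla\bar x),y)$ and $y\,\Box b(\nabla\bar x)$ are $O(\|y\|_\cM)$ in $L^\infty\cB_0$. The two lemmas and \eqref{lin} now give
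\be\label{scalar}
\begin{aligned}
\|(b(F)-b(\nabla\bar x_0))h\|_{N_0}&\lesssim(\rho+T)\|h\|_{N_0},\\
\|Q(b(F),y)\|_{N_0}+\|y\,\Box b(F)\|_{N_0}&\lesssim(\rho+T)\|y\|_\cM .
\end{aligned}
\ee

We write $\cR z=\cE'(x)z-\bar E\Box z$ in three ways. First, if $z$ itself is regular, the linear part of \eqref{E3} gives
\[
\cR z=(E_F-\bar E)\Box z+\cP^\perp\big(2Q(C^T,z)+(\Box C)^Tz\big)-\cP\big((\Box F)^Tz\big).
\]
By \eqref{scalar},
\be\label{Ra}
\|\cR z\|_{N_0}\lesssim(\rho+T)\|z\|_\cM .
\ee

Second, differentiate \eqref{E2}. We find that $\dv\cR z$ and $\curl\cR z$ are sums of terms as in \eqref{scalar}, with $y$ a component of $\nabla z$ and $h=\Box y$. Hence
\be\label{Rb}
\|\dv\cR z\|_{N_0}+\|\curl\cR z\|_{N_0}\lesssim(\rho+T)\|z\|_{S_1}.
\ee

Third, differentiate \eqref{E1}. With $C'=\cof'(F)\nabla z$,
\[
\cR z=(E_F-\bar E)\Box z+\cP^\perp\big(C'^T\Box x+Q(C'^T,x)+Q(C^T,z)\big)+\cP\big((\nabla z)^T\Box x\big).
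\]
Here $\|C'\|_\cM+\|\nabla z\|_\cM\lesssim\|z\|_{S_1}$. Split $\Box x=\Box w+\Box\bar x$. Lemma~\ref{prod} applies to the terms with $\Box w$. The terms with $\Box\bar x$ and the two null forms are $O(\|z\|_{S_1})$ in $L^\infty\cB_0$, since $\cB_1\cdot\cB_0\subset\cB_0$. Thus
\be\label{Rc}
\|\cR z\|_{N_0}\lesssim(\rho+T)\|z\|_{S_1}.
\ee

For $\sigma=1$, \eqref{keyest} follows from \eqref{Rb} and \eqref{Rc}. For $\sigma=0$, apply \eqref{Rc} to $P_0z$ and \eqref{Ra} to $(1-P_0)z$.
\end{proof}

\begin{proposition}\label{local}
There are $\delta_0>0$ and $c_0\ge1$, depending only on $d$ and $\Lambda$, with the following property. Let $0<\delta\le\delta_0$, $T(1+R)\le\delta$ and $I=[t_0,t_1]\subset[0,T]$. For data with $\|\p w(t_0)\|_{\cB_1}<\delta$ and a source with $\|g\|_{N_1}<\delta$, the equation $\cE(\bar x+w)=g$ has a solution on $I$ with
\[
\|w\|_{S_1}+\sup_I\|\p w\|_{\cB_1}<c_0\delta,\qquad\det F\ge\tfrac14 .
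\]
It is the only solution with $\|w\|_{S_1}\le4c_0\delta_0$. It is a smooth function of $(\p w(t_0),g)$, with bounded first and second derivatives. Two such solutions satisfy
\be\label{lip}
\sup_I\|\p(w-\tilde w)\|_{\cB_\sigma}\le c_0\big(\|\p(w-\tilde w)(t_0)\|_{\cB_\sigma}+\|g-\tilde g\|_{N_\sigma}\big),\qquad\sigma=0,1.
\ee
\end{proposition}

\begin{proof}
The equation is $\Box w=\Psi(w)$, where $\Psi(w)=\Box w-\bar E^{-1}(\cE(\bar x+w)-g)$. By \eqref{inv} and Proposition~\ref{key}, $\|\Psi(0)\|_{N_1}\lesssim\delta$. For the same reason there is $\rho_0=\rho_0(d,\Lambda)$ such that $\|\Psi'(w)z\|_{N_\sigma}\le\frac12\|z\|_{S_\sigma}$, $\sigma=0,1$, whenever $\|w\|_{S_1}\le\rho_0$ and $T\le\rho_0$.

Choose $c_0$ large, and then $\delta_0$ so small that $4c_0\delta_0\le\rho_0$. The contraction principle, applied to the unknown $\Box w\in N_1$, gives existence, uniqueness and the bound. The estimate for $\Psi'$ gives \eqref{lip}. Smoothness follows from the implicit function theorem, and the derivatives are bounded by differentiating $\Box w=\Psi(w)$. Finally $|F-\nabla\bar x_0|\lesssim c_0\delta_0$, so $\det F\ge1/4$ for small $\delta_0$.
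\end{proof}

\subsection{Existence and uniqueness}\label{sec:exist}

Let $U(0)\in\cB_1$ be admissible. Replace $x$ by $2^nx(2^{-n}t,2^{-n}\xi)$, $n\ge1$, and define $\bar U$ by applying $P_0$ to the dilated data. The rest of the dilated data has $\cB_1$ norm at most a constant times the tail
\be\label{tail}
\sum_{j\ge n}2^{jd/2}\|P_jU(0)\|
\ee
of the original data. When this is small we obtain a $(\Lambda,R)$-background with $\Lambda\simeq\|\p x(0)\|_\infty$ and $R=2^{nd/2}\|U(0)\|$. Note that $\Lambda$ does not depend on $n$. Proposition~\ref{local} and Lemma~\ref{equiv} give:
\begin{quote}
$(*)$ If \eqref{tail} is below a threshold depending only on a bound for $\|\p x(0)\|_\infty$, then \eqref{Lag} has a solution with $U\in C_t\cB_1$ for a time depending only on that bound, on $n$, and on $\|U(0)\|$.
\end{quote}
A suitable $n$ always exists. It can be chosen uniformly on compact subsets of $\cB_1$ and on bounded subsets of $H^s$, $s>d/2$.

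For uniqueness we use \eqref{lip} with $\sigma=0$ to compare an arbitrary solution with the flow just constructed. This kind of comparison goes back to Bressan \cite{Br}. For wave maps, uniqueness was deduced from difference estimates at lower regularity in \cite{MP}.

Let $x$ be any solution with $U\in C_t\cB_1$, and put $\delta=\delta_0/c_0$. After a dilation, $x=\bar x+w$, where $W=\p w$ satisfies $\|W\|_{\cB_1}<\delta$ on some interval $[0,T]$ with $T(1+R)\le\delta$. Let $\Phi_{t,\tau}$ be the map $\p w(\tau)\mapsto\p w(t)$ given by Proposition~\ref{local} with $g=0$, on the ball of radius $\delta_0$. On the ball of radius $\delta$ we have $\Phi_{t,\tau}=\Phi_{t,\tau'}\Phi_{\tau',\tau}$ for $\tau\le\tau'\le t$, because restrictions of the solution to subintervals remain in the uniqueness class.

If $\delta_0$ is small, then for all these solutions $E_F$ is a small perturbation of $\bar E$ on $\cB_0$, and so is invertible there. By \eqref{ode}, $W$ and the orbits of $\Phi$ then solve one and the same equation $\p_tW=f(t,W)$, where $f$ is bounded and continuous from a ball of $\cB_1$ to $\cB_0$. Fix $t\le T$ and put $G(\tau)=\Phi_{t,\tau}W(\tau)$. By \eqref{lip}, for $\theta>0$,
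\[
\|G(\tau+\theta)-G(\tau)\|_{\cB_0}\le c_0\|W(\tau+\theta)-\Phi_{\tau+\theta,\tau}W(\tau)\|_{\cB_0}.
\]
The right side is $O(\theta)$ uniformly in $\tau$, and $o(\theta)$ for each $\tau$. So $G$ is Lipschitz with zero right derivative, hence constant. This means $W(t)=\Phi_{t,0}W(0)$. Thus two solutions with the same data agree for a short time, and by continuity for as long as both exist.

We now have a maximal solution $U\in C([0,T_*)\to\cB_1)$. For $T<T_*$ the set $U([0,T])$ is compact, so finitely many applications of \eqref{lip} with $\sigma=1$ give continuous dependence on $[0,T]$. This proves Theorem~\ref{main} for $X=\cB_1$. The lower bound for $T_*$ follows from $(*)$.

\subsection{Sobolev regularity and continuous dependence}

As in \cite{EM}, we gain regularity from the translation invariance of a smooth solution map. Let $s=d/2+\gamma$ with $0<\gamma<2$. Write
\[
\mathsf d_yf=f(\cdot+y)-f,\qquad \mathsf d^2_yf=f(\cdot+y)+f(\cdot-y)-2f,
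\]
and let $\mu$ be the measure $|y|^{-d}dy$ on a small ball $|y|\le y_0$. Then
\be\label{diff}
\begin{gathered}
\|f\|_{H^s}\simeq\|f\|_{\cB_1}+\big\||y|^{-\gamma}\|\mathsf d_y^2f\|_{\cB_1}\big\|_{L^2(\mu)},\\
\big\||y|^{-\gamma/2}\|\mathsf d_yf\|_{\cB_1}\big\|_{L^4(\mu)}\lesssim\|f\|_{H^s}.
\end{gathered}
\ee
The upper bounds for the differences follow from $\|\mathsf d^l_yP_jf\|\lesssim\min(1,2^j|y|)^l\|P_jf\|$ and Young's inequality for sequences. The lower bound follows from $\cB_1\subset H^{d/2}$ and Plancherel's theorem.

Let $U(0)\in H^s$, and consider one of the time steps above. The solution map of Proposition~\ref{local} is defined on a ball of data, admissible or not, which contains the small translates of $U(0)$. By uniqueness it takes these to the translates of $U$. Taylor's formula gives
\be\label{taylor}
\sup_t\|\mathsf d^2_yU(t)\|_{\cB_1}\lesssim\|\mathsf d^2_yU(0)\|_{\cB_1}+\|\mathsf d_yU(0)\|^2_{\cB_1},\qquad|y|\le y_0.
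\ee
By \eqref{diff} and dominated convergence, $U\in C_tH^s$.

If $U_n(0)\to U(0)$ in $H^s$, then \eqref{taylor} holds uniformly for large $n$, and its right sides, multiplied by $|y|^{-\gamma}$, converge in $L^2(\mu)$. We already know that $U_n\to U$ in $C_t\cB_1$. The generalized dominated convergence theorem gives $U_n\to U$ in $C_tH^s$. Finitely many steps cover any $[0,T]$ with $T<T_*$.

If $s\ge d/2+2$, the case $\gamma=3/2$ bounds $\|\nabla V\|_\infty$ on $[0,T]$, uniformly for nearby data. The classical theory then gives regularity and continuous dependence in $H^s$. Theorem~\ref{main} is proved.

\section{Intermezzo: concentrated pulses}\label{sec:pulse}

In this section $x^0$ is a smooth solution on $[0,T]$ with $|\p x^0|\le\Lambda$, and $F^0$, $C^0$ are its gradient and cofactor matrix. We shall perturb its data at a scale $r\to0$. For times of order $r$ the perturbation sees an affine background and disperses. After that it travels as a linear wave.

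\subsection{Stability}

\begin{lemma}\label{stab}
There is $\delta_1>0$ depending only on $d,\Lambda$, and there are $\epsilon_1,c_1>0$ depending on $x^0$, such that the following holds. Let $z$ be regular on $I=[t_0,t_1]\subset[0,T]$, with
\[
\sup_I\|\p z\|_{\dB_1}\le\delta_1,\qquad\sup_I\|\p z\|\le\epsilon_1 .
\]
Let $x$ be a solution starting at $t_0$ such that
\[
\epsilon:=\|\p(x-x^0-z)(t_0)\|_{\cB_1}+\|\cE(x^0+z)\|_{L^1(I\to\cB_1)}\le\epsilon_1 .
\]
Then $x$ exists on $I$, and $\sup_I\|\p(x-x^0-z)\|_{\cB_1}\le c_1\epsilon$.
\end{lemma}

\begin{proof}
Dilate by $2^n$ as in Section~\ref{sec:exist}, with $n$ so large that the tails \eqref{tail} of $x^0$ are small at all times. Cut $I$ into intervals short enough for Proposition~\ref{local}; their number is bounded in terms of $x^0$. On each, use the background $\bar x$ obtained from $x^0$ at the left endpoint.

The constant $\delta_0$ depends only on $d,\Lambda$, and after the dilation $\|\p z\|_{\cB_1}\lesssim\delta_1+2^{nd/2}\epsilon_1$. So we can choose $\delta_1$ and $\epsilon_1$, with the stated dependence, so that the data of $w=x^0+z-\bar x$ and the source $g=\cE(x^0+z)$ are smaller than $\delta_0/2$. The $S_1$ norm of $w$ is continuous in the right endpoint, and as long as it is at most $4c_0\delta_0$ it is less than $c_0\delta_0$. Hence $w$ is the solution given by Proposition~\ref{local}. Now apply \eqref{lip} on the successive intervals, decreasing $\epsilon_1$ if necessary.
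\end{proof}

\subsection{Small perturbations of an affine map}

For $A'=\mathrm{Id}$, the global existence in the next lemma is due to \cite{ZZ}.

\begin{lemma}\label{small}
Let $A'\in SL(d,\R)$, $|A'|\le\Lambda$. Let $w_0,w_1\in C_c^\infty$ be such that the position $A'\xi+w_0$ and the velocity $w_1$ are admissible. If $\eta=\|(w_1,\nabla w_0)\|_{\dB_1}$ is small in terms of $d,\Lambda$, then the solution $A'\xi+w$ is smooth for all $t\ge0$, and $\sup_t\|\p w\|_{\dB_1}\lesssim_\Lambda\eta$. There is a free wave $w^+$ such that
\[
\lim_{t\to\infty}\|\p(w-w^+)(t)\|_{\dB_1}=0,\quad
\|\p(w-w^+)(0)\|_{\dB_1}\lesssim_\Lambda\eta^2,\quad \dv(A'^{-1}w^+)=0 .
\]
\end{lemma}

\begin{proof}
Since $\det F=1$, the function $\dv(A'^{-1}w)$ is a polynomial in $\nabla w$ with terms of degree at least two. Applying $\Box$ to it gives $\dv E_{A'}\Box w$. By \eqref{E2}, $\curl E_{A'}\Box w$ is a sum of terms $\nabla w\,\Box\nabla w$. The operator $E_{A'}^{-1}$ is a bounded Fourier multiplier. Let $\nu(t)$ be the $\dot S_0$ norm of $\nabla w$ on $[0,t]$, $t<T_*$. As long as $\nu\le1$, Theorem~\ref{thm:CH} gives
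\[
\|\Box w\|_{\dot N_1}\lesssim_\Lambda\nu^2,\qquad\nu\lesssim_\Lambda\eta+\nu^2 .
\]
By continuity, $\nu\lesssim_\Lambda\eta$ on $[0,T_*)$. Since $\|\p w\|$ is conserved, $(*)$ with $n=1$ shows that $T_*=\infty$.

The $2$-variations on $[0,\infty)$ of the dyadic pieces of $\int_0^te^{\pm i\tau D}\Box w\,d\tau$, weighted by $2^{jd/2}$, have sum $O(\eta^2)$. So these integrals converge in $\dB_1$ as $t\to\infty$, and Duhamel's formula provides $w^+$.

Free waves with data in $\dB_1$ tend to zero in $L^\infty$, by density and dispersion. Hence $\|\p w(t)\|_\infty\to0$, and
\[
\|\dv(A'^{-1}w)\|\lesssim_\Lambda\|\nabla w\|_\infty\|\nabla w\|\to0 .
\]
Each dyadic piece of $\dv(A'^{-1}w^+)$ is thus a free wave that tends to zero in $L^2$, and so it vanishes.
\end{proof}

\subsection{Waves on a slowly varying background}

For $0<r\le1$, the map $x^{(r)}(t,\xi)=r^{-1}x^0(rt,r\xi)$ is a solution on $[0,T/r]$. Let $\hat k=k/|k|$. For a smooth symbol $q(\tau,k)$, $0\le\tau\le T$, with compact support in $k\ne0$, put
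\[
[q](t,\xi)=(2\pi)^{-d}\int e^{i(k\cdot\xi+t|k|)}q(rt,k)\,dk .
\]
By Plancherel's theorem and stationary phase, for each $m$ and uniformly in $r$,
\be\label{disp}
\|[q](t)\|_{H^m}\lesssim1,\qquad\|[q](t)\|_{W^{m,\infty}}\lesssim(1+t)^{-1/2}.
\ee

\begin{lemma}\label{wkb}
Let $\mathbf a_0\in C_c^\infty(\R^d\setminus0\to\mathbb C^d)$ satisfy $C^0(0,0)k\cdot\mathbf a_0(k)=0$. There is a symbol $\mathbf a$, with $\mathbf a(0,k)=\mathbf a_0(k)$ and $|\mathbf a(\tau,k)|=|\mathbf a_0(k)|$, such that $z=\re[\mathbf a]$ satisfies
\[
\|\cE(x^{(r)}+z)(t)\|_{H^m}\lesssim(1+t)^{-3/2},\qquad0\le t\le T/r .
\]
The constant depends on $m,x^0,\mathbf a_0$, but not on $r$.
\end{lemma}

\begin{proof}
All errors below are measured in $H^m$. Note that $r\lesssim(1+t)^{-1}$. We draw two consequences from
\be\label{parts}
(\xi+t\hat k)\,e^{i(k\cdot\xi+t|k|)}=-i\nabla_ke^{i(k\cdot\xi+t|k|)}.
\ee
First, for $b\in C_b^\infty([0,T]\times\R^d)$,
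\be\label{ray}
b(rt,r\xi)[q]=[b_*q]+O(r),\qquad b_*(\tau,k)=b(\tau,-\tau\hat k).
\ee
Indeed, $b(rt,r\xi)-b_*(rt,k)=r(\xi+t\hat k)\cdot\beta(rt,r\xi,k)$, where all derivatives of $\beta$ are bounded on the support of $q$. After integration by parts, the error is $r$ times a uniformly smoothing pseudodifferential operator applied to a fixed free wave.

Second, by \eqref{parts} and $rt\le T$, the fields $\Gamma_0=t\p_t+\xi\cdot\nabla$ and $\Gamma_a=t\p_a+\xi^a\p_t$ take $[q]$ to functions of the same form, with symbols bounded uniformly in $r$. Klainerman's identity \cite{Kl}
\[
t\,Q(f,g)=\p_tf\,\Gamma_0g-\Gamma_af\,\p_ag
\]
and \eqref{disp} give
\be\label{null}
Q(\re[q],\re[q'])=O((1+t)^{-3/2}).
\ee

Now use \eqref{E3} with $x=x^{(r)}$. First derivatives of $F$ are $O(r)$ and second derivatives are $O(r^2)$, in $W^{m,\infty}$. Also
\[
\Box[\mathbf a]=2r\,[\,i|k|\p_\tau\mathbf a\,]+O(r^2).
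\]
Each term of \eqref{E3} that is at least quadratic in $z$ contains either a null form as in \eqref{null}, or a factor $r$ and two waves. By \eqref{disp} it is $O((1+t)^{-3/2})$. The term $(\Box F)^Tz$ is $O(r^2)$. For the two remaining terms, \eqref{ray} gives
\begin{align*}
\cP^\perp\Box(C^T[\mathbf a])&=2r\,\cP^\perp\big[\,i|k|\,\p_\tau\big((C^0_*)^T\mathbf a\big)\big]+O(r^2),\\
\cP(F^T\Box[\mathbf a])&=2r\,\cP\big[\,i|k|\,(F^0_*)^T\p_\tau\mathbf a\big]+O(r^2).
\end{align*}
In the first line we used $\p_\tau(b_*)=(\p_\tau b)_*-\hat k\cdot(\nabla b)_*$.

Put $\zeta=C^0_*k$, and define $\mathbf a$ by the linear equation
\[
\p_\tau\mathbf a=-\frac{\p_\tau\zeta\cdot\mathbf a}{|\zeta|^2}\,\zeta,\qquad\mathbf a(0,k)=\mathbf a_0(k).
\]
Then $\zeta\cdot\mathbf a$ is constant, hence zero, and so $|\mathbf a|$ is constant. Since $k\cdot(C^0_*)^T\mathbf a=\zeta\cdot\mathbf a=0$, the first main term vanishes. Since $(F^0_*)^T\zeta=k$, so does the second.
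\end{proof}

\subsection{Adding a pulse}

\begin{proposition}\label{pulse}
There are $\eta_0,c_2>0$, depending only on $d$ and $\Lambda$, with the following property. Suppose that $\p x^0(0,\xi)=(0,A')$ near $\xi=0$. Let $w_0,w_1$ be as in Lemma~\ref{small}, with $0<\eta\le\eta_0$. Let $x_r$ be the solution with data
\[
x_r(0)=x^0(0)+r\,w_0(\cdot/r),\qquad\p_tx_r(0)=\p_tx^0(0)+w_1(\cdot/r).
\]
For small $r$ it exists and is smooth on $[0,T]$. As $r\to0$, with $Z_r=\p(x_r-x^0)(T)$:
\begin{enumerate}
\item[(a)] $\limsup\|\p x_r\|_{L^\infty_{t,\xi}}\le\max\big(\|\p x^0\|_{L^\infty_{t,\xi}},\ \|\p x^0(0)\|_\infty+1\big)$;
\item[(b)] $Z_r\to0$ in $L^\infty$ and weakly in $H^{d/2}$;
\item[(c)] $\liminf\|Z_r\|_{\dot H^{d/2}}\ge\|(w_1,\nabla w_0)\|_{\dot H^{d/2}}-c_2\eta^2$.
\end{enumerate}
\end{proposition}

\begin{proof}
The data are admissible for small $r$. Take $w,w^+$ from Lemma~\ref{small}, and fix a small $\epsilon\in(0,\eta)$. We have $w^+=\re e^{itD}f$ with $A'^{-T}k\cdot\hat f=0$. Approximate $\hat f$ by a function in $C_c^\infty(\R^d\setminus0)$, and project the result onto the orthogonal complement of $A'^{-T}k$. This gives $\mathbf a_0$ as in Lemma~\ref{wkb} such that the free wave $w^\sharp=\re[\mathbf a_0]$ satisfies
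\[
\sup_t\|\p(w^+-w^\sharp)\|_{\dB_1}\le\epsilon .
\]
Let $z=\re[\mathbf a]$. Since $z$ is real, $|\mathbf a|=|\mathbf a_0|$, and $(\p_t+iD)z=iD[\mathbf a]+O(r)$, we have, uniformly in $t$,
\be\label{size}
\|\p z(t)\|_{\dB_1}\lesssim_\Lambda\eta+O(r),\qquad
\|\p z(t)\|_{\dot H^{d/2}}=\|\p w^\sharp(0)\|_{\dot H^{d/2}}+O(r).
\ee
By Lemmas~\ref{small} and \ref{wkb} and by \eqref{disp}, there is $L$, independent of $r$, such that
\[
\|\p(w-w^+)(L)\|_{\dB_1}\le\epsilon,\quad
\int_L^{T/r}\|\cE(x^{(r)}+z)\|_{\cB_1}dt\le\epsilon,\quad
\sup_{t\ge L}\|\p z\|_\infty\le\epsilon .
\]

Now let $r\to0$. Then $\p(z-w^\sharp)(L)\to0$ in every $H^m$. On $[0,L]$ the gradient of $x^{(r)}$ tends to $A'$ pointwise and boundedly, and its derivatives tend to zero uniformly. By \eqref{E3} and dominated convergence,
\[
\cE(x^{(r)}+w)\to\cE(A'\xi+w)=0\quad\text{in }L^1([0,L]\to H^m).
\]

Let $y=w$ for $t\le L$ and $y=z$ for $t>L$, and put $y_r(t,\xi)=r\,y(t/r,\xi/r)$. For small $r$ we have $\|\p y_r\|_{\dB_1}\lesssim_\Lambda\eta$ and $\|\p y_r\|=O(r^{d/2})$. On each of $[0,Lr]$ and $[Lr,T]$, the $L^1\cB_1$ norm of $\cE(x^0+y_r)$ is $\lesssim\epsilon$. The jump of $\p y_r$ at $t=Lr$ is $\lesssim\epsilon$ in $\cB_1$.

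Choose $\eta_0$, in terms of $d,\Lambda$ only, so that $\|\p y_r\|_{\dB_1}\le\delta_1$ and $|\p y_r|\le1$. Two applications of Lemma~\ref{stab} show that $x_r$ exists on $[0,T]$ and that
\be\label{close}
\limsup_{r\to0}\,\sup_{[0,T]}\|\p(x_r-x^0-y_r)\|_{\cB_1}\le c\,\epsilon ,
\ee
with $c$ independent of $\epsilon$. By Theorem~\ref{main}, $x_r$ is smooth.

For $t\le Lr$ we have $|\p x^0|\le\|\p x^0(0)\|_\infty+o(1)$, and for $t>Lr$ we have $|\p y_r|\le\epsilon$. As $\epsilon$ is arbitrary, \eqref{close} gives (a) and $\|Z_r\|_\infty\to0$. Since $Z_r$ is bounded in $\cB_1\subset H^{d/2}$, (b) follows. Finally, (c) follows from \eqref{size}, \eqref{close} and $\|\p(w^\sharp-w)(0)\|_{\dB_1}\lesssim_\Lambda\eta^2+\epsilon$.
\end{proof}

\section{At the scaling regularity: $s=\frac d2$}\label{sec:at}

We prove Theorem~\ref{ill} for $s=d/2$. A wave of Lagrangean frequency $k$ has Eulerian frequency $F^{-T}k$. We shall launch waves from a place where this is very small, and observe them when $F$ is close to $A$.

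\subsection{Choice of parameters}

Fix $\epsilon>0$ and $T=\epsilon/2$. Lemma~\ref{comp}, applied to the inverse of $x(T,\cdot)$, provides $M=M(d,A,\epsilon)>0$ such that
\be\label{M}
\|U(T)\|_\infty\le1,\quad\|V(T)\|_{H^{d/2}}\le1/\epsilon
\quad\Longrightarrow\quad\|U(T)\|_{\dot H^{d/2}}\le M .
\ee
Let $\kappa=\epsilon/(10M)$, $\Sigma=\mathrm{diag}(1,-1,0,\dots,0)$ and $\nabla^\perp=(\p_2,-\p_1,0,\dots,0)$. Choose $\ell$ so large that $A_*=Ae^{\ell\Sigma}$ satisfies
\[
|A_*^{-T}e_1|^{d/2}=\big(e^{-\ell}|A^{-T}e_1|\big)^{d/2}<\kappa .
\]
There is a vector field $g\in C_c^\infty(\R^d\setminus0)$ with
\be\label{g}
\dv(A_*^{-1}g)=0,\qquad\|g\|_{\dot H^{d/2}}=1,\qquad\|g\circ A_*^{-1}\|_{\dot H^{d/2}}<\kappa .
\ee
Indeed, take a multiple of $A_*\nabla^\perp(\chi(\xi)\cos\lambda\xi^1)$, with $0\ne\chi\in C_c^\infty(\R^d\setminus0)$. As $\lambda\to\infty$, the ratio of the two norms tends to $|A_*^{-T}e_1|^{d/2}$.

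Put $\Lambda=4+\max_{0\le\theta\le\ell}|Ae^{\theta\Sigma}|$. Starting from $x=A\xi$, we apply Proposition~\ref{pulse} finitely many times, each time to the solution obtained last, and maintain
\be\label{induct}
\|\p x(0)\|_\infty\le\Lambda-2,\qquad\|\p x\|_{L^\infty([0,T]\times\R^d)}<\Lambda,\qquad\|U(T)\|_\infty<1 .
\ee
The first inequality will be clear from the data. Given it, (a) and (b) preserve the other two if each new scale $r$ is small enough. In particular, $\eta_0$ and $c_2$ are the same at all steps.

\subsection{A large deformation of small norm}

Take $\psi\in C_c^\infty$ equal to $\xi^1\xi^2$ near the origin. For a large integer $n$, let $\phi$ be the flow of $\nabla^\perp\psi$ at time $\ell/n$. It preserves volume and equals $e^{\ell\Sigma/n}\xi$ near the origin. The map $\phi-\mathrm{id}$ has fixed compact support and is $O(1/n)$ in every $C^m$.

Let $A_j=Ae^{j\ell\Sigma/n}$. For $j=0,\dots,n-1$ add the pulse with
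\[
A'=A_j,\qquad w_0=A_j(\phi-\mathrm{id}),\qquad w_1=0 .
\]
For large $n$ its size is below $\eta_0$. On its support the initial gradient becomes $A_j\nabla\phi(\xi/r)$, which is bounded by $\Lambda-3$ and equals $A_{j+1}$ near the origin. So the next step is possible.

As $r\to0$, $\nabla w_0(\cdot/r)$ has $H^{d/2}$ norm $O(1/n)$ and tends weakly to zero. With small enough scales, each step therefore adds $O(n^{-2})$ to $\|U(0)\|^2_{H^{d/2}}$. After $n$ steps $\|U(0)\|_{H^{d/2}}=O(n^{-1/2})$, while $|F(0)|\le\Lambda$. By Lemma~\ref{comp} we can fix $n$ so that
\be\label{half}
\|V(0)\|_{H^{d/2}}<\epsilon/2 .
\ee
At this stage the initial velocity is zero, and $x(0,\xi)=A_*\xi$ near the origin.

\subsection{Norm inflation}

Let $m$ be a large integer and $\alpha=4M/\sqrt m$. Add $m$ more pulses, each with
\[
A'=A_*,\qquad w_0=0,\qquad w_1=\alpha g .
\]
They are admissible by \eqref{g}. For large $m$ we have $\eta\le\eta_0$ and $\alpha|g|\le1$, and the right side of (c) exceeds $\alpha/2$. Since $g$ vanishes near the origin, so does the initial velocity after each step. For small scales the supports of these pulses are disjoint, so \eqref{induct} is maintained.

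By (b) and (c), with small enough scales each step increases $\|U(T)\|^2_{\dot H^{d/2}}$ by at least $\alpha^2/4$. In the end $\|U(T)\|_{\dot H^{d/2}}\ge2M$. By \eqref{M} and \eqref{induct},
\[
\|V(T)\|_{H^{d/2}}>1/\epsilon .
\]

These steps do not change the initial deformation. Each adds $\alpha g(A_*^{-1}x/r)$ to the Eulerian velocity $v(0)$. As $r\to0$ this function tends weakly to zero in $H^{d/2}$, and by \eqref{g} its norm has a limit less than $\alpha\kappa$. With small enough scales,
\[
\|v(0)\|_{H^{d/2}}\le\sqrt m\,\alpha\kappa=4M\kappa<\epsilon/2 .
\]
Together with \eqref{half}, this gives $\|V(0)\|_{H^{d/2}}<\epsilon$. The data are smooth and compactly supported, so the case $s=d/2$ is proved.

\section{Below the scaling regularity: $0<s<\frac d2$}\label{sec:below}

Here $A=\mathrm{Id}$. It suffices to find smooth solutions on a fixed interval $[0,t_1]$, with data in $C_c^\infty$, along which
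\be\label{ratio}
\|V(0)\|_{H^s}\to\infty,\qquad\|V(t_1)\|_{\dot H^s}\big/\|V(0)\|_{H^s}\to\infty .
\ee
Indeed, let $\lambda^{d/2-s}=2\|V(0)\|_{H^s}/\epsilon$. Far enough along the family, $V(\lambda t,\lambda x)$ is as in Theorem~\ref{ill}, with $T=t_1/\lambda$. This use of scaling is familiar from \cite{CCT}. Our solutions are time dependent versions of the twist maps of the static theory \cite{ST}.

\subsection{Even dimensions}

Identify $\R^{2m}$ with $\mathbb C^m$, and let $\rho=|\xi|$. The map $x=e^{i\varphi(t,\rho)}\xi$ preserves volume and $|x|=\rho$. A direct computation gives
\[
\Box x=i\Big(\varphi_{tt}-\varphi_{\rho\rho}-\frac{2m+1}{\rho}\varphi_\rho\Big)x-(\varphi_t^2-\varphi_\rho^2)\,x .
\]
So if $\varphi$ is a smooth radial free wave in $\R^{2m+2}$ with compactly supported data, then $x$ is a smooth solution, with pressure
\[
p=-\int_{|x|}^\infty(\varphi_t^2-\varphi_\rho^2)\,\rho\,d\rho .
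\]
Fix such a wave $\varphi_1$ with $\varphi_1(0)=0$ and $\varphi_1(t_1)\not\equiv0$, and take $\varphi=M\varphi_1$. Then $\|V(0)\|_{H^s}=cM$ with $c>0$. At time $t_1$,
\[
M^{-1}u_a(x)=\p_\rho\varphi_1\,\frac{(e^{-iM\varphi_1}x)^a}{|x|}\;ix+O(M^{-1}).
\]
These functions are supported in a fixed ball, and $\sum_a\|M^{-1}u_a\|^2$ has a positive limit as $M\to\infty$. They tend weakly to zero, by the Riemann--Lebesgue lemma on the set where $\p_\rho\varphi_1\ne0$. By Rellich's theorem no subsequence of $M^{-1}(u_1,\dots,u_d)$ is bounded in $H^s$, for any $s>0$. Hence
\be\label{even}
M^{-1}\|V(t_1)\|_{\dot H^s(\R^{2m})}\to\infty\qquad(s>0),
\ee
which gives \eqref{ratio}.

\subsection{Odd dimensions}

Let $d=2m+1$ and $\xi=(\xi',\xi^d)\in\mathbb C^m\times\R$. Take $\chi\in C_c^\infty(\R)$ equal to $1$ on $[-1,1]$. With $\varphi=M\varphi_1$ and $L\ge1$, put
\[
x=\big(e^{i\chi(\xi^d/L)\varphi(t,|\xi'|)}\xi',\ \xi^d\big).
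\]
This motion preserves volume, so its Eulerian field $V^L$ satisfies \eqref{con} and the second equation of \eqref{Eul} exactly.

Fix $M$ and an integer $n>d/2+1$. With the pressure $\chi(x^d/L)^2p(t,|x'|)$, the error in the first equation is $O(L^{-1})$ in $C^n$ and is supported in a set of measure $O(L)$. It is therefore $O(L^{-1/2})$ in $H^n$. Also, $V^L$ is bounded in $W^{n+1,\infty}$ uniformly in $L$. Let $V$ be the solution with data $V^L(0)$, and let $\tilde V=V-V^L$. The usual energy estimate for the symmetric system \eqref{Eul} gives
\[
\frac d{dt}\|\tilde V\|_{H^n}\lesssim_M(1+\|\tilde V\|_{H^n})\|\tilde V\|_{H^n}+L^{-1/2}.
\]
So for large $L$ the solution $V$ exists on $[0,t_1]$, and $\|\tilde V(t_1)\|_{H^n}\le1$.

We have $\|V(0)\|_{H^s}\simeq ML^{1/2}$, uniformly in $M$ and $L$. In the slab $|x^d|\le L$ the field $V^L$ coincides with the solution in dimension $2m$. Hence
\[
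\|V^L(t_1)\|_{\dot H^s(\R^d)}^2\ge\int_{-L}^L\|V^L(t_1,\cdot,x^d)\|^2_{\dot H^s(\R^{2m})}\,dx^d=2LM^2\omega(M),
\]
where $\omega(M)\to\infty$ by \eqref{even}. Letting $M\to\infty$, with $L=L(M)$ large, we obtain \eqref{ratio}. Theorem~\ref{ill} is proved.

\appendix

\section{Norms of products}\label{app:prod}

\begin{proof}[Proof of Lemma~\ref{oper}]
Let $\tilde P_l$ be a slightly wider projection with $\tilde P_lP_l=P_l$, and put
\[
K(t)=e^{\pm itD}P_j\cL(t)\tilde P_le^{\mp itD},\qquad G(t)=\int_{-\infty}^te^{\pm i\tau D}P_lh\,d\tau .
\]
The derivative $K'$ is obtained by replacing $\cL$ with $\p_t\cL\pm i[D,\cL]$. So, as operators on $L^2$,
\[
\|K\|\lesssim2^{-d|j-l|}\langle\cL\rangle,\qquad\|K'\|\lesssim2^{-d|j-l|}\big(\langle\cL\rangle+\langle\p_t\cL\rangle\big).
\]
We have
\[
\int_{-\infty}^te^{\pm i\tau D}P_j\cL P_lh\,d\tau=K(t_0)G(t)+\int_IK'(\tau)\,1_{t\ge\tau}\big(G(t)-G(\tau)\big)\,d\tau .
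\]
A fixed operator on $L^2$ acts on $U^2$ with at most the same norm, and $\|1_{t\ge\tau}(G-G(\tau))\|_{U^2}\le2\|G\|_{U^2}$. Both facts are clear for atoms. Hence
\[
\|P_j\cL P_lh\|_Y\lesssim2^{-d|j-l|}\Big(\sup_I\langle\cL\rangle+\int_I\langle\p_t\cL\rangle\,dt\Big)\|P_lh\|_Y .
\]
Since $0\le d/2-1+\sigma<d$, we can sum in $j$ and $l$.

For the assertion about $\cM$, write $\Box(\beta y)=\beta\Box y+2Q(\beta,y)+y\Box\beta$ and estimate the last two terms in $L^\infty\cB_0$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{prod}]
For functions with spectrum in $|k|\ge1$, the norms of $N_0$ and $\dot N_0$ are equivalent, and so are those of $\cM$ and $\dot S_0$. We move the low frequencies into this region. Let $e=e^{10i\xi^1}$. By Lemma~\ref{oper}, multiplication by $e^{\pm1}$ is bounded on $N_0$ and $\cM$. The function $eP_0f$ is obtained from $ef$ by a multiplier supported in $8\le|k|\le12$. Therefore
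\be\label{shift}
\|f\|_{N_0}\lesssim\|f\|_{\dot N_0}+\|ef\|_{\dot N_0}.
\ee

Split $y=y_{lo}+y_{hi}$, with spectra in $|k|\le64$ and $|k|\ge32$. Bernstein's inequality and Lemma~\ref{oper} bound $y_{lo}h$. Write $h=h_1+e^{-1}h_2$, where $h_1=(1-P_0)h$ and $h_2=eP_0h$. By \eqref{shift},
\[
\|y_{hi}h\|_{N_0}\lesssim\sum_{l=-1}^1\sum_{i=1}^2\|(e^ly_{hi})h_i\|_{\dot N_0}.
\]
All factors on the right have spectrum in $|k|\ge1$, so Theorem~\ref{thm:CH} gives the first estimate.

In $Q(y,y')$, the terms with a low factor are bounded in $L^\infty\cB_0$, by $\cB_1\cdot\cB_0\subset\cB_0$. Theorem~\ref{thm:CH} bounds $(1-P_0)Q(y_{hi},y'_{hi})$. Bernstein's inequality gives $\|P_0Q(y_{hi},y'_{hi})\|\lesssim\|\p y\|\,\|\p y'\|$. The bound for $yy'$ now follows from $\Box(yy')=y\Box y'+y'\Box y+2Q(y,y')$ and the product law at $t_0$.
\end{proof}

\section{Norms in Euler and Lagrange coordinates}\label{app:comp}

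\begin{proof}[Proof of Lemma~\ref{comp}]
Both $\nabla\phi$ and its inverse are bounded. By Hadamard's theorem, $\phi$ is a bi-Lipschitz diffeomorphism. This settles $\theta=0$ and $\theta=1$, and interpolation gives $0<\theta<1$.

The space $H^s\cap L^\infty$ is an algebra. For $s\ge d/2$ it multiplies $H^{\theta'}$, $0\le\theta'<s$, by the fractional Leibniz rule and the Sobolev embedding. The identities
\[
\nabla(f\circ\phi)=(\nabla\phi)^T\,(\nabla f)\circ\phi,\qquad(\nabla f)\circ\phi=(\cof\nabla\phi)\,\nabla(f\circ\phi)
\]
therefore carry the assertion from $\theta-1$ to $\theta$, as long as $\theta<s+1$. By real interpolation it holds for $\cB_1$ as well.

In the second part, $\phi_n^{\pm1}\to\phi^{\pm1}$ locally uniformly. For $f\in C_c^\infty$, the functions $f\circ\phi_n^{\pm1}$ converge in $L^2$. They are bounded in $H^{s+1/2}$, where $s$ is the regularity index of $X$, and so they converge in $X$. Density and the uniform bounds give the general case.
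\end{proof}

\end{document}
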